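# Khovanov homology on surfaces detects simple curves, minimal genus and trivial knotoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a compact oriented surface. We prove that the mod 2 Asaeda–Przytycki–Sikora homology of a link $L\subset\Sigma\times I$ determines which curves and arcs of $\Sigma$ can be made disjoint from a diagram of $L$. This proves the conjecture of Xie and Zhang that the homology has rank 2 only for simple closed curves, previously known in genus zero and for the torus. It also shows that the homology recognizes minimal genus representatives of virtual knots. We deduce that Khovanov homology detects the trivial knotoid and the knot-type knotoids on every surface, including the plane, and computes the height of every knotoid of height at most 4.

## 1. Introduction

Throughout, $\mathbb F=\mathbb Z/2$, $I=[-1,1]$, and $\Sigma$ is a compact connected oriented surface. All Khovanov and Floer groups have coefficients in $\mathbb F$.

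Knotoids are open-ended knot diagrams on a surface [Tu]. Gügümcü and Lambropoulou [GL] proved Alexander and Markov theorems for planar knotoids, as a step towards a quantum-algebraic theory. A basic question is how much quantum invariants can detect. Gügümcü and Kauffman asked whether Khovanov homology detects the trivial knotoid [GK, Question (6)]. We answer this by solving a more general problem about links in thickened surfaces.

Call a simple closed curve *trivial* if it bounds a disc, and *essential* otherwise. Let $\Gamma$ be the set of isotopy classes of unoriented essential curves in $\Sigma$. The Khovanov homology of a link $L\subset\Sigma\times I$, defined in [APS], is graded by the free abelian group on $\Gamma$:
$$\mathrm{APS}(L)=\bigoplus_{\lambda\in\mathbb Z\Gamma}\mathrm{APS}^\lambda(L).$$
Let $c\subset \Sigma$ be a simple closed curve or a properly embedded arc, and let $i$ denote geometric intersection number. Put
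$$\|\lambda\|_c=\sum_\gamma|\lambda_\gamma|\,i(\gamma,c),\qquad d_c(L)=\max\{\|\lambda\|_c:\mathrm{APS}^\lambda(L)\neq0\}.$$
Let $w_c(L)$ be the least number of points in which a diagram of $L$ meets $c$.

**Theorem A.** *Suppose $\Sigma$ is not the closed torus. For every $L$ and $c$ we have $\mathrm{APS}(L)\ne0$ and*
$$\min\{w_c(L),4\}\le d_c(L)\le w_c(L),\qquad d_c(L)\equiv w_c(L)\pmod 2 .$$
*Hence $d_c(L)=w_c(L)$ whenever $w_c(L)\le5$. In particular, $L$ can be isotoped off $c\times I$ if and only if $d_c(L)=0$.*

For the closed torus, the last sentence is [XZ2, Theorem 1.2].

**Theorem B.** *For every $\Sigma$ and every nonempty link $L\subset\Sigma\times I$, we have $\dim\mathrm{APS}(L)\ge2$. Equality holds if and only if $L$ is isotopic to a simple closed curve in $\Sigma\times\{0\}$.*

This is the question of Xie and Zhang [XZ2], stated as Conjecture 1.1 in [LXZ].

**Corollary C.** *Let $\Sigma$ be closed. A knot $K\subset\Sigma\times I$ is a minimal genus representative of its virtual knot if and only if $d_c(K)>0$ for every essential curve $c$.*

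For a knotoid $K$, Section 7 defines the Khovanov homology $\mathrm{Kh}(K)$, graded by classes of curves, and a number $h_{\mathrm{Kh}}(K)$ read off from the gradings. On $S^2$, $\mathrm{Kh}(K)$ is Kutluay's winding homology [Kut] with coefficients in $\mathbb F$, and $h_{\mathrm{Kh}}$ is half the span of the winding grading.

The *height* $h(K)$ is the least number of crossings between a diagram and an embedded arc joining its endpoints. Call $K$ *knot-type* if it has a diagram contained in a disc, with both endpoints on the boundary of the disc.

**Theorem D.** *Let $K$ be a knotoid or multi-knotoid in the plane or in any compact connected oriented surface.*

1. *$\dim \mathrm{Kh}(K)=1$ if and only if $K$ is the trivial knotoid.*
2. *$\mathrm{Kh}(K)$ is supported in a single curve grading if and only if $K$ is knot-type.*
3. *$\min\{h(K),4\}\le h_{\mathrm{Kh}}(K)\le h(K)$.*

By the Markov theorem of [GL], a labeled braidoid is therefore $L$-equivalent to the trivial one exactly when its closure has one-dimensional homology.

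### Previous results

- Theorem B was known for the disc and sphere (Kronheimer–Mrowka [KM]), the annulus and torus (Xie–Zhang [XZ1, XZ2]), and all surfaces of genus zero (Li–Xie–Zhang [LXZ, Theorem 1.2]). I know of no earlier case of genus at least two, or of genus one with boundary.
- For a spanning arc $c$ of the annulus, the equality $d_c=w_c$ is Grigsby's categorified wrapping number conjecture. It is known for several families, including alternating links [DZ]. The norm detection theorem of [XZ1] gives the lower bound $\min\{w_c,2\}$. Ren [Re] found an annular knot with wrapping number 4 whose Kauffman bracket has annular degree at most 2. So Theorem A fails for the bracket.
- Dye and Kauffman [DK] gave a sufficient condition for minimal genus using the bracket. Corollary C gives a necessary and sufficient condition using its categorification.
- Trivial spherical and planar knotoids are detected by branched covers [BBHL]. For spherical knotoids, Theorem D(1) and (2) are closely related to the torus theorems of [XZ2]. Planar knotoids lead to the twice-punctured torus, which the results above do not cover.

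I do not prove $d_c=w_c$ in general, and I make no claim about rational coefficients.

### Method

The earlier proofs compare the rank and gradings of Khovanov homology with those of one instanton homology group. We instead show that vanishing of $\mathrm{APS}(L)$ in a range of gradings forces vanishing for *every* cobordism functor satisfying one simple axiom (Theorem 3.1). We can then embed $\Sigma\times I$ in a 3-manifold adapted to $c$, in which even a separating curve gives a nonzero homology class. Heegaard Floer homology of branched double covers supplies the functor.

The spectral sequence used is due to Ozsváth and Szabó [OS2]. Roberts [Ro] and Grigsby–Wehrli [GW] applied it to annular links. The filtration in §3.2 is a form of Bar-Natan's delooping [BN], and a filtration with a similar purpose appears in [LXZ]. Section 3.1 uses the cell modules of [GrL]. Lemma 4.2 is in the spirit of [Ed].

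## 2. The complex

A *multicurve* is an embedded closed 1-manifold in $\Sigma$, possibly empty. A diagram $D$ with $n$ crossings has resolutions $D_v$, for $v\in\{0,1\}^n$, which are multicurves.

Assign $\langle v_+,v_-\rangle$, in grading $0$, to each trivial circle. Assign $W=\langle w_+,w_-\rangle$ to each essential circle, with $w_\pm$ in grading $\pm\gamma$, where $\gamma$ is the class of the circle. The complex is the sum over $v$ of the tensor products of these spaces. Define
$$\mathrm{cup}(1)=w_+\otimes w_-+w_-\otimes w_+,\qquad \mathrm{cap}(w_\pm\otimes w_\mp)=1,\qquad \mathrm{cap}(w_\pm\otimes w_\pm)=0 .$$
The differential is the sum of the following saddle maps, extended by the identity on uninvolved circles.

**(a)** *Three trivial circles.* The merge sends $v_+v_+\mapsto v_+$, $v_\pm v_\mp\mapsto v_-$ and $v_-v_-\mapsto0$. The split sends $v_+\mapsto v_+v_-+v_-v_+$ and $v_-\mapsto v_-v_-$.

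**(b)** *A trivial circle merges into, or splits from, an essential circle.* The merge sends $v_+w\mapsto w$ and $v_-w\mapsto0$. The split sends $w\mapsto v_-w$.

**(c)** *Two essential circles merge to a trivial circle, or the reverse.* The merge sends $ww'\mapsto \mathrm{cap}(ww')v_-$. The split sends $v_+\mapsto\mathrm{cup}(1)$ and $v_-\mapsto0$.

**(d)** *No trivial circle is involved.* The map is zero.

These are all the cases. A pair of pants cannot have exactly two trivial boundary curves. A saddle from one circle to one circle involves only nonseparating curves.

The graded homology $\mathrm{APS}(L)$ is a link invariant [APS]. Two properties are immediate from the formulas.

- **Symmetry.** Exchanging $w_+$ and $w_-$ on all circles in one class $\gamma$ is a chain automorphism. So $\dim \mathrm{APS}^\lambda$ is unchanged when one coefficient of $\lambda$ changes sign.
- **Inclusion.** If $\Sigma\subset\Sigma'$ is $\pi_1$-injective, a diagram in $\Sigma$ has the same complex in both surfaces. The gradings are related by $\mathbb Z\Gamma(\Sigma)\to\mathbb Z\Gamma(\Sigma')$.

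If $D$ meets $c$ in $w$ points, then so does each $D_v$. Every generator then has $\|\lambda\|_c\le w$ and $\|\lambda\|_c\equiv w \pmod 2$. This proves the upper bound and the parity statement in Theorem A.

## 3. A vanishing theorem

In Sections 3 and 4, $\Sigma$ is closed of genus at least 2, $c$ is an essential curve, and $N=\Sigma\times I$. We identify $\Sigma$ with $\Sigma\times\{0\}$.

Let $\mathrm{Cob}$ be the category of links in the interior of $N$. Its morphisms are smooth cobordisms in $(\operatorname{int}N)\times[0,1]$, possibly nonorientable, up to isotopy relative to the boundary.

Suppose $\Omega\subset N$ is an embedded surface whose boundary circles are divided into incoming and outgoing ones. Choose a function $\Omega\to[0,1]$ that is $0$ exactly on the incoming circles and $1$ exactly on the outgoing ones. Its graph is a cobordism $[\Omega]$, which depends only on the isotopy class of $\Omega$ relative to its boundary. We extend it by the product on any link components disjoint from $\Omega$.

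Each trivial circle $U$ of a multicurve bounds a unique disc $\delta_U\subset\Sigma$. Push its interior into $\Sigma\times(-1,0)$ to obtain $\hat\delta_U$. These discs are disjoint if outer discs are pushed deeper. They define a birth $\iota_U$ and a death $\epsilon_U$. Births and deaths of distinct circles commute. They also commute with ambient isotopies of $\Sigma$ and with saddles not involving those circles.

A *skein functor* is a functor $F$ from $\mathrm{Cob}$ to finite-dimensional $\mathbb F$-vector spaces such that
$$0\to F(X-U)\xrightarrow{\ \iota_U\ }F(X)\xrightarrow{\ \epsilon_U\ }F(X-U)\to0\tag{1}$$
is exact for every trivial circle $U$ of every multicurve $X$. For a diagram $D$, let $F[D]$ be the complex $\bigoplus_vF(D_v)$ whose differential is the sum of the saddle maps.

**Theorem 3.1.** *Let $m\in\mathbb Z$, let $D$ be a diagram of $L$, and let $F$ be a skein functor. Suppose that*

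- *$\mathrm{APS}^\lambda(L)=0$ whenever $\|\lambda\|_c>m$, and*
- *$F(X)=0$ for every multicurve $X$ transverse to $c$ with $|X\cap c|\le m$.*

*Then $F[D]$ is acyclic.*

### 3.1 Temperley–Lieb complexes

Let $\mathrm{TL}(a,b)$ be the $\mathbb F$-span of the Temperley–Lieb diagrams from $a$ points to $b$ points, with closed loops equal to $0$. Let $\Lambda\subset\mathbb Z\Gamma$ be the set of nonnegative combinations of pairwise disjoint classes. Define a category $\mathcal T$ with object set $\Lambda$ and
$$\mathrm{Hom}(\lambda,\mu)=\bigotimes_\gamma \mathrm{TL}(\lambda_\gamma,\mu_\gamma).$$
Each basis diagram factors uniquely as a cap diagram $\lambda\to\nu$ followed by a cup diagram $\nu\to\mu$. Call $\nu\in\Lambda$ its *through-degree*, and put $|\nu|=\sum\nu_\gamma$. Composition does not increase any coordinate of the through-degree.

The maps cup and cap define a functor
$$V(\lambda)=\bigotimes_\gamma W^{\otimes\lambda_\gamma}$$
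from $\mathcal T$ to $\mathbb Z\Gamma$-graded vector spaces. This functor is faithful. To see this, bend strands to reduce to $\mathrm{TL}(0,2n)$. The lexicographically first term in the image of a matching has $w_+$ at the left end and $w_-$ at the right end of each arc, and this term determines the matching.

Let $\mathcal I$ be the ideal of $\mathcal T$ spanned by the diagrams whose through-degree satisfies $\|\nu\|_c\le m$.

**Lemma 3.2.** *Let $C$ be a bounded complex of finite formal sums of objects of $\mathcal T$. Suppose $V(C)$ is acyclic in all gradings $\lambda$ with $\|\lambda\|_c>m$. Then $\mathrm{id}_C$ is homotopic to a map with entries in $\mathcal I$.*

*Proof.* Let $\Delta_\nu(\lambda)$ and $\nabla_\nu(\lambda)$ be the quotients of $\mathrm{Hom}(\nu,\lambda)$ and $\mathrm{Hom}(\lambda,\nu)$ by the diagrams of through-degree different from $\nu$. They are functors of $\lambda$, with bases the cup diagrams and the cap diagrams respectively.

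Let $V_k(\lambda)$ be the sum of the images of all $V(f)$, for $f:\nu\to\lambda$ with $|\nu|\le k$. In characteristic 2, the quotient of $V(\nu)$ by the images of all cups is
$$S_\nu=\bigotimes_\gamma\mathrm{Sym}^{\nu_\gamma}W.$$
We obtain graded surjections, natural in $\lambda$:
$$\bigoplus_{|\nu|=k}\Delta_\nu(\lambda)\otimes S_\nu\longrightarrow V_k(\lambda)/V_{k-1}(\lambda).\tag{2}$$
There are $\binom nj-\binom n{j-1}$ cup diagrams from $n-2j$ points to $n$ points, and
$$\sum_{0\le j\le n/2}(n-2j+1)\left(\binom nj-\binom n{j-1}\right)=2^n .$$
Counting dimensions shows that the maps (2) are isomorphisms.

We claim that $\Delta_\nu(C)$ is acyclic whenever $\|\nu\|_c>m$. Only finitely many of these complexes are nonzero, so if the claim fails we may choose a counterexample with $|\nu|$ maximal. By (2), the part of $V(C)$ in grading $\nu$ is filtered with one subquotient $\Delta_{\nu'}(C)$ for each $\nu'\ge\nu$ congruent to $\nu$ mod 2. For $\nu'\ne\nu$ we have $\|\nu'\|_c>m$ and $|\nu'|>|\nu|$, so these subquotients are acyclic. The whole complex is acyclic by hypothesis. Hence $\Delta_\nu(C)$ is acyclic, a contradiction.

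Now filter the complex $\mathrm{End}(C)/\mathcal I$ by total through-degree. The associated graded complex is
$$\bigoplus_{\|\nu\|_c>m}\Delta_\nu(C)\otimes\nabla_\nu(C),$$
which is acyclic. So the cycle $\mathrm{id}_C$ is a boundary modulo $\mathcal I$. ∎

### 3.2 Removing trivial circles

Let $t$ be a set of trivial circles of a multicurve $X$. For $P\subset t$, write $\iota_P$ and $\epsilon_P$ for the composites of the corresponding births and deaths. We have
$$\ker\epsilon_t=\sum_{U\in t}\operatorname{im}\iota_U.\tag{3}$$
The inclusion $\supset$ is clear. For the other, suppose $\epsilon_ty=0$ and fix $U_1\in t$. By induction on $|t|$ and surjectivity of $\epsilon_{U_1}$, we can write $\epsilon_{U_1}y=\sum_{U\neq U_1}\iota_U\epsilon_{U_1}y_U$. Then $y-\sum_{U\ne U_1}\iota_Uy_U$ lies in $\operatorname{im}\iota_{U_1}$ by (1).

Give $P$ the degree $|P|-|t-P|$. Let $F^{\ge j}(X)$ be the sum of the images of the $\iota_P$ with $P$ of degree at least $j$.

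Given $x\in F(X-t)$ and $P\subset t$, choose $y\in F(X-P)$ with $\epsilon_{t-P}y=x$. By (3), the class of $\iota_Py$ in the associated graded space does not depend on $y$. Label the circles of $P$ by $v_+$ and those of $t-P$ by $v_-$. This defines a surjection
$$F(X-t)\otimes\bigotimes_{U\in t}\langle v_+,v_-\rangle\longrightarrow\operatorname{gr}F(X).\tag{4}$$
By (1) the dimensions agree, so (4) is an isomorphism. It is compatible with ambient isotopies of $\Sigma$. Unless stated otherwise, $t$ will be the set of all trivial circles.

In cases (b) and (c), the two essential circles of the saddle cobound an annulus $\Omega\subset\Sigma$. It is the union of the saddle's pair of pants and the disc $\delta_U$, so it contains no other essential circle.

**Lemma 3.3.** *A saddle map $f$ lowers the filtration by at most one. Under (4), the induced map of degree $-1$ is given by formulas (a)–(d), with the identity, cap or cup on the $W$ factors in (b) and (c) replaced by $F([\Omega])$.*

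*Proof.* First filter using only the trivial circles involved in the saddle. In case (d), source and target are concentrated in degree $0$, so the map of degree $-1$ is zero.

In the other cases, after a small isotopy the three circles bound a pair of pants $\Pi\subset\Sigma$ disjoint from all other circles, and the saddle is $[\Pi]$.

In case (a), the union of $\Pi$ with any two of the three pushed discs is an embedded disc in $\Sigma\times[-1,0]$. This manifold is irreducible, so that disc is isotopic to the third pushed disc. The isotopy can be taken below $\Sigma$, away from the other circles.

For a merge $U_1,U_2\to U$, this gives
$$f\iota_1\iota_2=\iota_U,\qquad \epsilon_Uf\iota_1=\epsilon_2,\qquad\epsilon_Uf\iota_2=\epsilon_1 .$$
These are the three nonzero merge formulas. The target has nothing in degree $-3$, so $v_-v_-\mapsto0$.

For a split $U\to U_1,U_2$, it gives
$$\epsilon_1\epsilon_2f=\epsilon_U,\qquad \epsilon_2f\iota_U=\iota_1,\qquad\epsilon_1f\iota_U=\iota_2 .$$
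The first identity gives $v_-\mapsto v_-v_-$. With (3), it also gives $f\iota_Ux=\iota_1y_1+\iota_2y_2$ for some $y_1,y_2$. The other two identities and the injectivity of births give $\epsilon_2y_1=\epsilon_1y_2=x$. Thus $v_+\mapsto v_+v_-+v_-v_+$.

In cases (b) and (c), put $\hat\Omega=\Pi\cup\hat\delta_U$. If $U$ is incoming, then $f\iota_U=F([\hat\Omega])$, and $v_-\mapsto 0$ because the target is concentrated in degree $0$. If $U$ is outgoing, then $\epsilon_Uf=F([\hat\Omega])$. These are the stated formulas.

Finally, all these maps commute with births and deaths of the uninvolved trivial circles. By the definition of (4), the same formulas therefore hold for the full filtration, with the identity on uninvolved labels. Once the uninvolved trivial circles are removed, $\hat\Omega$ is isotopic to $\Omega$. ∎

### 3.3 A skein functor gives a functor on $\mathcal T$

Fix a hyperbolic metric on $\Sigma$. By the collar lemma, the simple closed geodesics have annular neighbourhoods that are disjoint whenever the geodesics are. For $\lambda\in\Lambda$, let $X_\lambda$ consist of $\lambda_\gamma$ standard parallel circles in the collar of each $\gamma$.

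Taking the product with $S^1$ turns cap and cup diagrams into cobordisms in these collars. Send a basis diagram to $F$ of its caps followed by $F$ of its cups.

**Lemma 3.4.** *This makes $\lambda\mapsto F(X_\lambda)$ a linear functor on $\mathcal T$.*

*Proof.* A cup diagram into $\mu$ followed by a cap diagram out of $\mu$ lies in the collars of the classes in $\mu$, which are disjoint. Isotopies of diagrams there give isotopies of cobordisms. It remains to check that a closed loop gives zero.

An innermost closed loop gives the union of a product $X\times[0,1]$ with a torus, where $X$ has no trivial circles. The torus bounds a thin tube around a curve in $(\Sigma-X)\times\{1/2\}$. Tilt this curve so that the time function has one minimum and one maximum on it. The cobordism becomes a birth, a split into two small circles, an isotopy, a merge of those two circles, and a death.

By Lemma 3.3, the birth and split send $x\in F(X)$ to an element of $F^{\ge0}$ with class $x\otimes(v_+v_-+v_-v_+)$. The isotopy preserves this description. The merge gives an element whose class in degree $-1$ is $2x\otimes v_-=0$. This element lies in the image of the birth, so the death kills it. ∎

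A multicurve $X$ without trivial circles is isotopic to a unique $X_\lambda$. The resulting isomorphism $F(X)\cong F(X_\lambda)$ does not depend on the isotopy. Indeed, suppose $h_s$ is an ambient isotopy with $h_0=\mathrm{id}$ and $h_1(X)=X$. Then $h_1$ is isotopic to the identity through diffeomorphisms preserving $X$; this is a standard consequence of [FM, Theorem 3.18]. Appending such an isotopy does not change the cobordism traced by $X$, and it produces a loop in $\mathrm{Diff}_0(\Sigma)$. That group is contractible [EE], so the cobordism is isotopic to the product.

Under these identifications, $F([\Omega])$ is the identity in case (b), because $[\Omega]$ is the trace of an isotopy. In case (c), an isotopy to standard position carries $\Omega$ to the annulus between two adjacent circles in one collar. This uses that $\Sigma$ is not a torus. So $F([\Omega])$ is the image of the corresponding cap or cup of $\mathcal T$.

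### 3.4 Proof of Theorem 3.1

Define $C$ to have one summand for each resolution $D_v$ and each labeling of its trivial circles by $v_\pm$. That summand is the class in $\Lambda$ of the essential part of $D_v$. Formulas (a)–(d) define a matrix $d$ whose entries are zero, identities, caps and cups.

By construction, $V(C)$ is the complex of Section 2. Since $V$ is faithful, $d^2=0$.

Filter $F[D]$ by shifting the filtration of $F(D_v)$ up by $\sum_i v_i$. By Lemma 3.3 and §3.3, this is a finite filtration by subcomplexes, and its associated graded complex is $F(C)$.

If $\|\nu\|_c\le m$, then $X_\nu$ can be isotoped to meet $c$ in at most $m$ points, so $F(X_\nu)=0$. Hence $F$ kills $\mathcal I$. By Lemma 3.2, $F(C)$ is contractible. Therefore $F[D]$ is acyclic. ∎

## 4. A Thurston norm inequality

For a closed oriented surface $R$, let $\chi_-(R)$ be the sum of $-\chi$ over its nonspherical components. It is a nonnegative even integer. The Thurston norm $x(\beta)$ is the least value of $\chi_-$ on embedded surfaces representing $\beta$.

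**Proposition 4.1.** *Let $Y\supset N$ be a closed connected oriented 3-manifold with $\pi_2(Y)=0$. Let $G\subset Y$ be a closed oriented surface without sphere components, transverse to $\partial N$, with $G\cap N=c\times I$. Suppose $\mathrm{APS}^\lambda(L)=0$ whenever $\|\lambda\|_c>m$. Then $[G]$ is represented by an embedded surface $R$, transverse to $L$, with*
$$2\chi_-(R)+|R\cap L|\le2\chi_-(G)+m .$$

### 4.1 Results quoted from Heegaard Floer theory

Here $Z$ is a closed connected oriented 3-manifold with a basepoint.

**(H1)** $\widehat{HF}(Z)=\bigoplus_{\mathfrak s}\widehat{HF}(Z,\mathfrak s)$ is functorial for connected cobordisms equipped with a path joining the basepoints. Each cobordism map is a sum over the $\mathrm{Spin}^c$ structures on the cobordism. See [OS3], with the foundations in [JTZ, Ju, Ze].

**(H2)** There is an identification $\widehat{HF}(Z\#S^1\times S^2)=\widehat{HF}(Z)\otimes\langle\theta_+,\theta_-\rangle$. The 1-handle map is $y\mapsto y\otimes\theta_+$. The map of the dual 3-handle sends $y\otimes\theta_-\mapsto y$ and $y\otimes\theta_+\mapsto0$ [OS3].

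**(H3)** For an $n$-component framed link in $Z$, there is a spectral sequence converging to $\widehat{HF}(Z)$. Its $E^1$ page is $\bigoplus_{v\in\{0,1\}^n}\widehat{HF}(Z_v)$, where the $Z_v$ are the surgered manifolds, and $d^1$ is the sum of the 2-handle maps [OS2, Theorem 4.1].

**(H4)** For every $\beta\in H_2(Z;\mathbb Z)$,
$$x(\beta)=\max\{\langle c_1(\mathfrak s),\beta\rangle:\widehat{HF}(Z,\mathfrak s)\ne0\}.$$
This combines the adjunction inequality with the nonvanishing theorem of [OS1], in the untwisted form of [HN, Theorem 2.2] and [Ni, Theorem 2.3]. Nonvanishing over $\mathbb Q$ implies nonvanishing over $\mathbb F$.

Suppose $\beta$ is represented by a surface disjoint from the surgery link. Then the spectral sequence in (H3) splits according to $\langle c_1(\mathfrak s),\beta\rangle$. Indeed, each polygon counted by its differential determines a $\mathrm{Spin}^c$ structure on a surgery cobordism, restricting to those of the input and output. The two copies of the surface are homologous in that cobordism.

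### 4.2 Descending from a branched cover

Let $p:Z\to Y$ be a double cover branched along a link $J$. The *transfer* $\tilde\alpha$ of $\alpha\in H_2(Y)$ is represented by the preimage of any surface that represents $\alpha$ and is transverse to $J$. It satisfies $p_*\tilde\alpha=2\alpha$.

**Lemma 4.2.** *If $\pi_2(Y)=0$, then $\alpha$ is represented by an embedded surface $R$, transverse to $J$, with $2\chi_-(R)+|R\cap J|\le x(\tilde\alpha)$.*

*Proof.* Let $\tau$ be the covering involution. Consider closed oriented embedded surfaces $S\subset Z$, without sphere components, such that
$$p_*[S]=2\alpha,\qquad\chi_-(S)\le x(\tilde\alpha),\qquad S\pitchfork\tau S .$$

Such surfaces exist. Take a norm-minimizing representative of $\tilde\alpha$ and discard its spheres, which map to zero in $H_2(Y)$. Make it transverse to $\mathrm{Fix}(\tau)$, with tangent planes at the intersection points that are not $\tau$-invariant. Away from those points, use general position.

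Choose $S$ so that $S\cap\tau S$ has as few circles as possible. We claim that none of these circles bounds a disc in $S$ or $\tau S$. Otherwise, by symmetry, there is a disc $E\subset\tau S$ with $E\cap S=\partial E=b$. There are two cases.

*Case $\tau b\ne b$.* Then $E$ and $\tau E$ are disjoint. Compress $S$ along $E$, inside a neighbourhood of $E$ disjoint from its own $\tau$-image, and discard spheres. This removes $b$ and $\tau b$ from the intersection and creates no new circles.

*Case $\tau b=b$.* Replace $S$ by $S'=(S-\tau E)\cup E$, with its corner rounded. This surface is homeomorphic to $S$, and its class differs from $[S]$ by the class of a sphere. Near $b$, the surfaces $S$ and $\tau S$ cut out four quadrants. The corner of $S'$ is rounded into the quadrant between $S-\tau E$ and $E$. The corner of $\tau S'$ is rounded into the opposite quadrant, between $\tau S-E$ and $\tau E$. So $b$ disappears and no new circle appears.

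Both cases contradict minimality, which proves the claim.

Form the oriented cut-and-paste sum $\tilde R$ of $S$ and $\tau S$. This can be done equivariantly. If $g$ is a defining function for $S$, positive on its positive side, then $(g,g\circ\tau)$ are normal coordinates along $S\cap\tau S$, and $\tau$ exchanges them. Round the first and third quadrants symmetrically.

By the claim, every piece of $\tilde R$ has $\chi\le0$. So $\tilde R$ has no sphere components, and $-\chi(\tilde R)\le2x(\tilde\alpha)$.

The involution preserves $\tilde R$ and its coorientation, so $\tilde R$ is transverse to $\mathrm{Fix}(\tau)$. After smoothing near $J$, the quotient $\bar R=\tilde R/\tau$ is an embedded oriented surface in $Y$ transverse to $J$. We have $2[\bar R]=p_*[\tilde R]=4\alpha$. Since $H_2(Y)$ is torsion-free, $[\bar R]=2\alpha$.

For each component $R_i$ of $\bar R$,
$$-2\chi(R_i)+|R_i\cap J|=-\chi(p^{-1}R_i)\ge0,$$
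and these numbers sum to at most $2x(\tilde\alpha)$. A surface representing $2\alpha$ is a disjoint union of two surfaces, each representing $\alpha$ [Th, Lemma 1]. For one of the two, the sum is at most $x(\tilde\alpha)$. Discard its spheres to obtain $R$. ∎

### 4.3 Proof of Proposition 4.1

Put $\alpha=[G]$. On a parallel copy of $\Sigma$ just outside $N$, choose a nonempty multicurve $B$ homologous to $L$ mod 2. By surgery along subarcs of $c$, arrange that $e=|B\cap G|$ is $0$ or $1$. Put
$$k=2\chi_-(G)+m+e,$$
and fix a basepoint in $Y-(N\cup B)$.

For a link $X\subset N$, define
$$F(X)=\bigoplus_Z\ \bigoplus_{\langle c_1(\mathfrak s),\tilde\alpha\rangle>k}\widehat{HF}(Z,\mathfrak s).$$
Here $Z$ runs over the isomorphism classes of double covers of $Y$ branched along $X\cup B$, with a chosen lift of the basepoint. These covers are connected, and isomorphisms between them are unique. If there is no such cover, then $F(X)=0$.

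*$F$ is a functor.* Based double covers of a connected manifold $M$, branched along a given proper submanifold of codimension two, exist exactly when its dual class in $H^2(M;\mathbb F)$ vanishes. They then form a torsor over $H^1(M;\mathbb F)$. Restriction from $Y\times[0,1]$ to either end is an isomorphism on cohomology.

Hence, for a cobordism $Q$ from $X$ to $X'$, each based cover for $X$ extends uniquely to a cover of $Y\times[0,1]$ branched along $Q\cup (B\times[0,1])$. The vertical path through the basepoint lifts to it. The transfers of $\alpha$ at the two ends are homologous, through the preimage of a transverse copy of $G\times[0,1]$. So the maps of (H1) preserve $\langle c_1,\tilde\alpha\rangle$ and make $F$ a functor.

*$F$ is a skein functor.* A birth lifts to a 1-handle, and the corresponding death lifts to the dual 3-handle. By (H2), sequence (1) is exact for each value of $\langle c_1,\tilde\alpha\rangle$.

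*$F$ vanishes on multicurves meeting $c$ at most $m$ times.* For such a multicurve $X$, the preimage of $G$ in any cover has
$$\chi_-=2\chi_-(G)+|X\cap c|+e\le k .$$
So $F(X)=0$ by (H4).

Theorem 3.1 now shows that $F[D]$ is acyclic for a diagram $D$ of $L$.

Fix a cover $Z$ branched along $L\cup B$; one exists by the choice of $B$. As in [OS2], a small ball around each crossing lifts to a solid torus. The resolutions of that crossing lift to two surgeries on its core, and the saddle lifts to the 2-handle cobordism between them. We orient $Y$ so that the direction of the surgery cube agrees with that of $F[D]$. This choice does not affect the proposition.

Apply (H3), sum over the covers $Z$, and keep the summands with $\langle c_1,\tilde\alpha\rangle>k$. This is allowed because $G$ can be taken disjoint from the crossing balls. We get a spectral sequence with $E^1=F[D]$ converging to $F(L)$. Hence $F(L)=0$, and (H4) gives $x(\tilde\alpha)\le k$ in $Z$.

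Lemma 4.2 gives a surface $R$ representing $\alpha$ with
$$2\chi_-(R)+|R\cap L|+|R\cap B|\le 2\chi_-(G)+m+e .$$
Since $|R\cap B|\equiv e\pmod 2$, we have $|R\cap B|\ge e$. The proposition follows. ∎

## 5. Proof of Theorem A

It remains to prove that $\mathrm{APS}(L)\neq0$, and that $m=d_c(L)\le3$ implies $w_c(L)\le m$.

If $c$ is a trivial curve or an arc cutting off a disc, then $w_c(L)=0$. For the sphere, $\mathrm{APS}$ is ordinary Khovanov homology, which is nonzero. So two cases remain.

### 5.1 Closed surfaces of genus at least two

**The ambient manifold.** Let $c$ be essential. Let $\phi$ be a Dehn twist about a curve that meets $c$ essentially. Then the unoriented curves $\phi^j(c)$, for $j\in\mathbb Z$, are pairwise non-isotopic. Let $Y_0$ be the mapping torus
$$Y_0=(\Sigma\times\mathbb R)/\big((z,s)\sim(\phi(z),s+10)\big).$$

Remove thin open tubular neighbourhoods of $c\times\{-3\}$ and $c\times\{3\}$. This gives a manifold $M\supset N$ with boundary tori $T_-$ and $T_+$. It is irreducible, because $Y_0$ is irreducible and the removed curves are not null-homotopic. Its boundary is incompressible, because an irreducible manifold with a compressible boundary torus is a solid torus.

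Glue $T_+$ to $T_-$ by an orientation-reversing map that closes the annulus $(c\times[-3,3])\cap M$ to an oriented torus $G$. Call the resulting manifold $Y$, and let $T$ be the image of $T_\pm$. Then $T$ is incompressible and $Y$ is irreducible, so $\pi_2(Y)=0$.

If $\mathrm{APS}(L)=0$, Proposition 4.1 with $m=-1$ gives a contradiction. So $\mathrm{APS}(L)\neq0$.

Now suppose $m=d_c(L)\le3$. Proposition 4.1 gives a surface $R$ homologous to $G$ with
$$2\chi_-(R)+|R\cap L|\le m\le3 .$$
Since $\chi_-(R)$ is even, it is zero. After discarding spheres, $R$ is a union of tori meeting $L$ at most $m$ times.

**Extracting an annulus.** Make $R$ transverse to $T$. Remove the circles of $R\cap T$ that are trivial in $T$, by compressing along innermost discs of $T$ and discarding spheres. This keeps $R$ a union of tori in the same class. It adds no intersections with $L$, because $T$ misses $L$.

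The remaining circles are essential in $T$, hence also in $R$. They are parallel in $T$, and their signed sum is the class of $G\cap T$. So $T$ cuts the tori it meets into annuli whose boundary curves are parallel to $G\cap T$.

Each such annulus lifts to $\Sigma\times\mathbb R$. The ends of a lift lie next to curves of the form $\phi^j(c)\times\{\pm3+10j\}$. The two ends are freely homotopic, so they have the same $j$.

An essential curve in $\Sigma$ is not freely homotopic to its reverse. Therefore an annulus with both ends on $T_+$ contributes zero to the class of $R\cap T_+$. That class is nonzero, so some annulus joins $T_-$ to $T_+$.

Its lift $A$ with $j=0$ is an embedded annulus in $\Sigma\times\mathbb R$. It has core homotopic to $c$, its ends lie on opposite sides of $N$, and it meets $L\subset N$ at most $m$ times. Remove the trivial circles of $A\cap\partial N$ as before. The remaining circles cut $A$ into annuli, one of which lies in $N$ and joins $\Sigma\times\{-1\}$ to $\Sigma\times\{1\}$.

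An incompressible spanning annulus in $\Sigma\times I$ is ambient isotopic to a vertical one [Wa, §3]. The isotopy taking this annulus to $c\times I$ carries $L$ to a link meeting $c\times I$ at most $m$ times. Thus $w_c(L)\le m$.

### 5.2 Surfaces with boundary

Glue to $\Sigma$ a connected surface of genus two with the same boundary. This gives a closed surface $\Sigma'$ in which $\Sigma$ is $\pi_1$-injective. By the inclusion property and §5.1, $\mathrm{APS}(L)\ne0$.

Let $c$ be an essential curve or arc with $m=d_c(L)\le3$. If $c$ is closed, put $c'=c$. Otherwise, close $c$ to a curve $c'$ by a nonseparating arc of the added surface. In that case $c'$ forms no bigon with $\partial\Sigma$, so it is essential.

The inclusion property gives $d_{c'}(L)\le m$. By §5.1, an isotopy in $\Sigma'\times I$ takes $L$ to a link $L_1$ meeting $c'\times I$ at most $m$ times.

Let $\tilde\Sigma\to\Sigma'$ be the cover corresponding to $\pi_1\Sigma$. It consists of a copy of $\Sigma$ with half-open annuli attached along its boundary. Let $\tilde c$ be the component of the preimage of $c'$ that contains $c$. If $c$ is closed, then $\tilde c=c$. If $c$ is an arc, the absence of bigons prevents $\tilde c$ from returning to $\Sigma$, so $\tilde c$ consists of $c$ and two proper rays. In both cases $(\tilde\Sigma,\tilde c)$ is diffeomorphic to the interior of $(\Sigma,c)$, by a map that is the identity near the diagram of $L$.

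Lift the isotopy, starting from the copy of $L$ in $\Sigma\times I$. The final link projects bijectively to $L_1$, so it meets $\tilde c\times I$ at most $m$ times. Hence $w_c(L)\le m$. ∎

## 6. Proofs of Theorem B and Corollary C

**Theorem B.** The closed torus is [XZ2, Theorem 1.3], and genus zero is [LXZ, Theorem 1.2]. Let $\Sigma$ be any other surface.

The complex of a nonempty link has even dimension, so its homology does too. The homology is nonzero by Theorem A. Thus $\dim\mathrm{APS}(L)\ge2$, and a simple closed curve gives equality.

Conversely, suppose the dimension is 2. By symmetry, every grading in the support is a multiple of one class $\gamma$. There is a nonseparating curve $c$ with $i(\gamma,c)=0$. Take $\gamma$ itself if it is nonseparating, and otherwise take a curve on a side of $\gamma$ that has positive genus.

Then $d_c(L)=0$. By Theorem A, $L$ has a diagram in the surface obtained by cutting $\Sigma$ along $c$. This surface is connected and $\pi_1$-injective, has nonempty boundary, and has smaller genus. By the inclusion property, the homology computed there still has dimension 2. Induction on the genus completes the proof. ∎

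**Corollary C.** By Kuperberg's theorem [Kup], a representative of a virtual knot has minimal genus exactly when it cannot be isotoped off $c\times I$ for any essential curve $c$. Apply Theorem A, or [XZ2, Theorem 1.2] if $\Sigma$ is a torus. ∎

## 7. Knotoids

### 7.1 Definitions

Let $K$ be a knotoid or multi-knotoid diagram in a surface $\Sigma_0$. For planar knotoids, take $\Sigma_0$ to be a large disc. Remove small open discs around the two endpoints. This gives a tangle diagram with two ends in a surface $\Sigma_1$.

Attach an oriented band to $\Sigma_1$ joining the two ends, and call the result $\Sigma$. Closing the tangle along the core of the band gives a link $\hat K\subset\Sigma\times I$. Its diagram meets the cocore $b$ of the band once. Since $\Sigma$ has boundary, Theorem A applies.

Every resolution of $\hat K$ has one *long circle*, which passes through the band. It is essential and is not isotopic to any circle missing $b$. By (a)–(d), the differential preserves its class and its label. So $\mathrm{APS}(\hat K)$ is the sum of two isomorphic parts. Define $\mathrm{Kh}(K)$ to be the part in which the long circle is labeled $w_+$.

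Equivalently, $\mathrm{Kh}(K)$ is computed from the resolutions of $K$ by giving the open strand a one-dimensional space. Its *curve grading* records the class of the long circle and the grading of the other circles.

A *shortcut* is a proper arc in $\Sigma_1$ that joins the two new boundary circles and misses the band. Define
$$h_{\mathrm{Kh}}(K)=\min\{d_c(\hat K):c\text{ a shortcut}\}.$$

Reidemeister moves on $K$ change $\hat K$ by isotopy. Isotopies of $\Sigma_0$ change $(\Sigma,\hat K)$ by diffeomorphisms that preserve the set of shortcuts. Hence $\dim\mathrm{Kh}(K)$, the number of curve gradings in its support, and $h_{\mathrm{Kh}}(K)$ are knotoid invariants.

When $\Sigma_0=S^2$, the surface $\Sigma_1$ is an annulus and every circle other than the long one is trivial. The class $a_k$ of the long circle is determined by its algebraic intersection number $k$ with a fixed shortcut. Up to a shift, $k$ is the winding grading of [Kut], and all values that occur have the same parity. The shortcuts form a family $c_j$, for $j\in\mathbb Z$, with $i(a_k,c_j)=|k-j|$. So $h_{\mathrm{Kh}}$ is half the span of the winding grading.

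### 7.2 Proof of Theorem D

**Lemma 7.1.** *Let $K$ be a tangle with two ends in $\Sigma_1\times I$, where $\Sigma_1$ is any compact connected oriented surface with boundary. Form $\hat K$ as above. Let $c\subset\Sigma_1$ be a proper arc missing the band. Then $K$ is isotopic, relative to the boundary, to a tangle meeting $c\times I$ at most $w_c(\hat K)$ times.*

*Proof.* By isotopy extension, there is a properly embedded disc $E\subset\Sigma\times I$ with $\partial E=\partial(c\times I)$ that meets $\hat K$ in $w_c(\hat K)$ points. In general position it meets $b\times I$ in circles disjoint from $\hat K$.

Take a circle that is innermost in $b\times I$. It bounds discs $\delta\subset b\times I$ and $\delta'\subset E$. The sphere $\delta\cup\delta'$ bounds a ball, so it meets $\hat K$ an even number of times. Since $|\delta\cap\hat K|\le1$, it follows that $|\delta\cap\hat K|\le|\delta'\cap\hat K|$. Replace $\delta'$ by a parallel copy of $\delta$.

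Repeating this makes $E$ disjoint from $b\times I$ without increasing $|E\cap\hat K|$. Cutting along $b\times I$, we may regard $E$ as a disc in $\Sigma_1\times I$. This manifold is irreducible, so an ambient isotopy fixed on the boundary carries $E$ to $c\times I$. ∎

Such tangle isotopies are realized by Reidemeister moves away from the endpoints, so they preserve the knotoid.

**Part (3).** A diagram and a shortcut realizing the height give $h_{\mathrm{Kh}}(K)\le h(K)$. Suppose $h_{\mathrm{Kh}}(K)=d_c(\hat K)\le3$ for a shortcut $c$. Theorem A gives $w_c(\hat K)=d_c(\hat K)$, and Lemma 7.1 gives $h(K)\le h_{\mathrm{Kh}}(K)$.

**Part (2).** For a knot-type diagram, all resolutions have the same long circle up to isotopy, and all other circles are trivial. So there is a single curve grading.

Conversely, suppose there is a single curve grading. By symmetry, it is just the class of a long circle. That circle meets $\Sigma_1$ in an embedded arc $a$.

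If $\Sigma_1$ is not a disc, it contains a nonseparating proper arc $c$ that misses $a$ and the band. If $a$ is nonseparating, take a parallel copy of $a$. Otherwise, take a nonseparating arc on a side of $a$ that is not a disc.

Then $d_c(\hat K)=0$. By Theorem A and Lemma 7.1, the tangle can be isotoped off $c\times I$. Cut $\Sigma_1$ and $\Sigma$ along $c$. The fundamental group of the new $\Sigma$ is a free factor of the old one, so distinct curve classes in the new surface are distinct in the old. By the inclusion property, the homology computed in the new surface still has a single curve grading.

Each cut lowers the first Betti number of $\Sigma_1$. After finitely many cuts, the tangle diagram lies in a disc with its ends on the boundary. So $K$ is knot-type.

**Part (1).** The trivial knotoid has one-dimensional homology. Conversely, suppose $\dim\mathrm{Kh}(K)=1$. By the proof of (2), we may assume that $\Sigma_1$ is a disc, so that $\Sigma$ is an annulus and $\dim\mathrm{APS}(\hat K)=2$. By Theorem B, $\hat K$ is isotopic to a simple closed curve in the annulus. Hence the closure of the tangle in $S^3$ is the unknot. A tangle with two ends in a ball whose closure is the unknot is trivial. So $K$ is the trivial knotoid. ∎
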